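# The periodic tiling conjecture fails in the plane but holds up to multiplicity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite union of axis-parallel rectangles that tiles the plane by translations but admits no periodic tiling. We also prove that every bounded measurable set that tiles $\mathbb R^d$ by translations, with any multiplicity, tiles with some multiplicity by a lattice. For convex polytopes this solves a problem of Gravin, Robins and Shiryaev in all dimensions. It also shows that every bounded translational tile has a Riesz basis of exponentials.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be bounded and measurable, with positive measure. It *$k$-tiles* with a locally finite multiset $\Lambda$ if $\sum_{\lambda\in\Lambda}1_\Omega(x-\lambda)=k$ almost everywhere. It *tiles* if $k=1$, and *multi-tiles* if it $k$-tiles for some $k\ge1$. Lattices have full rank, and *periodic* means invariant under a lattice.

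Can arbitrary translations achieve anything that lattices cannot? Venkov and McMullen [Ve, Mc] proved that every convex translational tile is a lattice tile. Yang and Zong [YZ] proved that a planar convex body that $k$-tiles with $k\le4$ is a parallelogram or a centrally symmetric hexagon, and hence a lattice tile. The general question has two standard forms.

**The periodic tiling conjecture** asserts that every tile admits a periodic tiling.

- It holds on the line [LW], in $\mathbb Z^2$ [Bh], for topological discs [Ke], and for rational polygonal sets [DGGM1].
- It fails in high dimension [GT], and a counterexample in dimension three has been announced [OA].
- The case of $\mathbb R^2$ remained open. De Dios Pont, Grebík, Greenfeld and Madrid [DGGM2] proved that an axis-parallel polygonal tile has a tiling set that is a finite union of translated lattices, which might be incommensurable.

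**The problem of Gravin, Robins and Shiryaev** [GRS, Problem 7.3] asks whether every convex polytope that multi-tiles also multi-tiles with a lattice.

- Liu [Liu] and Yang [Ya] proved this in the plane, using a structure theorem of Kolountzakis [Ko1].
- Liu proved it whenever $\Lambda$ is a finite union of translated lattices. By [GKRS], this covers the convex polytopes in $\mathbb R^3$ other than two-flat zonotopes.
- The problem remained open for every $d\ge3$.

We settle both questions.

**Theorem 1.** *There is a finite union of axis-parallel rectangles that tiles $\mathbb R^2$ by translations but has no periodic tiling.*

**Theorem 2.** *Every bounded measurable set that multi-tiles $\mathbb R^d$ by translations multi-tiles with a lattice.*

Thus two is the least dimension in which the periodic tiling conjecture fails, and the incommensurable lattices of [DGGM2] cannot be avoided. The tile in Theorem 1 is disconnected. Theorem 2 needs no convexity or boundary regularity, and gives no bound on the new multiplicity.

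Kolountzakis [Ko2], extending Grepstad and Lev [GL], proved that a bounded measurable lattice multi-tile has a Riesz basis of exponentials. Hence:

**Corollary 3.** *If a bounded measurable set $\Omega$ tiles or multi-tiles $\mathbb R^d$ by translations, then $L^2(\Omega)$ has a Riesz basis of exponentials.*

An orthogonal basis, as Fuglede conjectured, need not exist even in the plane [Zh].

Sections 2–3 prove Theorem 1, and Sections 4–7 prove Theorem 2. The two parts are independent, as is their notation. Throughout, $\Delta_v=\delta_v-\delta_0$, and an empty convolution product is $\delta_0$.

## 2. A configuration in a finite group

Our tile will fill one family of horizontal strips periodically. It will fill the complementary strips with an irrationally sheared period lattice. A tiling with such incommensurable parts appears in [Bo, §3.2]. The task is to prevent either lattice from serving the whole plane. We do this with divisibility obstructions, by $9$ for one lattice and by $25$ for the other. The use of auxiliary rank-two factors was suggested by Zhang's example [Zh].

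Put
$$(\ell_1,\ell_2,\ell_3)=(11,16,13),\qquad (r_1,r_2,r_3)=(17,19,23),\qquad (p_1,p_2)=(3,5).$$
These eight numbers are pairwise coprime. Let $N$ be their product and let $G=(\mathbb Z/N)^2$. We describe a point of $G$ by the residues $t_i,u_i,v_s$ of its horizontal coordinate and the residues $x_i,y_i,z_s$ of its vertical coordinate, taken modulo $\ell_i,r_i,p_s$ respectively. When necessary, residues are identified with their least nonnegative representatives.

### Sites and labels

Call $x=(x_1,x_2,x_3)\in X=\prod_i\mathbb Z/\ell_i$ the *site* of the point. Call $x_1,x_2,x_3$ *low* if they are less than $10,14,7$ respectively, and *high* otherwise. Let $X_1$ consist of the sites with at least two low coordinates, and let $X_2=X\setminus X_1$.

An *$i$-line* is obtained by varying $x_i$ alone. It is *pure* if it lies in $X_1$ or in $X_2$, that is, if its two fixed coordinates are of the same kind.

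Define a label $\iota(x)\in\{1,2,3\}$ as follows.

- If one coordinate differs in kind from the other two, $\iota(x)$ is its index.
- If all are low, $\iota(x)$ is $1$ or $2$ according as $x_1+x_2$ is even or odd.
- If all are high, $\iota(x)$ is $2$ or $3$ according as $x_2+x_3$ is even or odd.

The $\iota(x)$-line through $x$ is always pure. For $i=1,2,3$, the number of sites labelled $i$ on a pure $i$-line is
$$6,\ 9,\ 6\quad\text{in }X_1,\qquad\qquad 10,\ 15,\ 10\quad\text{in }X_2.$$
These numbers are divisible by $p_1$ and by $p_2$ respectively. So we can choose $c(x)\in\mathbb Z/p_s$ for $x\in X_s$ such that, on each pure $i$-line in $X_s$, the sites labelled $i$ take every value of $c$ equally often. For $z\in\mathbb Z/p_s$ put
$$\varphi_{s,x}(z)=\iota(x)z+c(x)\quad(x\in X_s),\qquad \varphi_{s,x}(z)=0\quad(x\notin X_s).$$

Let $l\subset X_s$ be a pure $i$-line. The function $\varphi_{s,x}(z)-iz$ on $l\times\mathbb Z/p_s$ takes each value exactly $\ell_i$ times. Number the points of each fibre by $\tau_i(x,z)\in\mathbb Z/\ell_i$. Then
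$$(x,z)\mapsto\bigl(\tau_i(x,z),\ \varphi_{s,x}(z)-iz\bigr)\ \text{ is a bijection }\ l\times\mathbb Z/p_s\to\mathbb Z/\ell_i\times\mathbb Z/p_s.\tag{2.1}$$

### Translation sets and tiles

Let $S_s\subset G$ consist of the points with $x\in X_s$ such that $v_1=\varphi_{1,x}(z_1)$, $v_2=\varphi_{2,x}(z_2)$, and, for each $i$:

- $u_i=0$ and $t_i=\tau_i(x,z_s)$, if the $i$-line through $x$ is pure;
- $y_i=0$ and $t_i=0$, otherwise.

Fix $i$. Call a residue $y$ modulo $r_i$ *active* if $y<\ell_i$. For active $y$, let $a_i(y)\in X$ have $i$th coordinate $y$ and other coordinates zero. For inactive $y$, put $a_i(y)=0$. Define the following $N$-element subsets of $G$.

- For permutations $\pi_j$ of $\mathbb Z/r_j$, the set $B_i(\pi)$ is given by
$$x=a_i(y_i),\qquad u_j=\pi_j(y_j)\ \ (j=1,2,3),\qquad z_1=z_2=0.$$
 Write $B_i=B_i(\mathrm{id})$.
- For $m\in\mathbb Z/p_s$, the set $C_i(s,m)$ is defined like $B_i$, except that for active $y_i$ the condition $z_s=0$ is replaced by $v_s=mz_s$.
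- The set $C_i^*(s)$ is defined like $C_i(s,i)$, except that for active $y_i$ the condition $u_i=y_i$ is replaced by $u_i=t_i\in\{0,\dots,\ell_i-1\}$.

All the sets $B_i(\pi)$ have the same number of points in any given horizontal row. For fixed $i,s$, the same is true of the sets $C_i(s,m)$ and $C_i^*(s)$. Finally put
$$E_{i,s}=\{g\in G:\ x-a_i(y_i)\in X_s\}.$$
The sets $E_{i,1},E_{i,2}$ partition $G$, and each is a union of horizontal rows.

**Lemma 2.1.** *The translates of $F$ by $S_s$ partition $E_{i,s}$ whenever $F$ is one of*
$$B_i(\pi),\qquad C_i^*(s),\qquad C_i(s,m)\ \text{ with }m\not\equiv1,2,3 \pmod{p_s},\qquad C_i(3-s,1).$$

*Proof.* We solve $g=f+w$ with $f\in F$ and $w\in S_s$. The site of $w$ must lie on the $i$-line $l$ through the site of $g$.

Suppose first that $l$ is not pure, or that $F\ne C_i^*(s)$, or that $u_i(g)$ is inactive. Then $y_i(f)$ is determined. If $l$ is not pure, it equals $y_i(g)$. If $l$ is pure, it is read off from $u_i(f)=u_i(g)$. Hence the site $x=x(g)-a_i(y_i(f))$ of $w$ is determined, and it lies in $X_s$ exactly when $g\in E_{i,s}$. Assume that it does.

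In each of the planes $(v_1,z_1)$ and $(v_2,z_2)$, the components of $f$ and $w$ are confined to two nonparallel lines, so there is exactly one choice for them. For $F=C_i^*(s)$ and active $y_i(f)$, the lines are nonparallel because $l$ is then not pure, so that $\iota(x)\neq i$. This determines each $t_j(w)$, and hence each $t_j(f)$.

Now both $u_i(f)$ and $y_i(f)$ are known, and the free coordinate among $u_i(w),y_i(w)$ is determined. For $j\ne i$ there is exactly one choice in the plane $(u_j,y_j)$, because the graph of a permutation tiles that plane with either axis.

In the remaining case $l$ is pure, $F=C_i^*(s)$, and $u_i(g)$ is active. Here $g\in E_{i,s}$ exactly when $l\subset X_s$; assume this. Then $y_i(f)$ is active and $t_i(f)=u_i(g)$. So $x=x(w)$ and $z=z_s(w)$ must satisfy
$$\tau_i(x,z)=t_i(g)-u_i(g),\qquad \varphi_{s,x}(z)-iz=v_s(g)-iz_s(g).$$
By (2.1) there is exactly one solution. It determines $x_i(f)$, and hence $y_i(f)$. The other coordinates are found as before. ∎

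For each of the eight pairs $(s,m)$ with $m\in\mathbb Z/p_s$, define an index $i(s,m)$ and a set $K_{s,m}$. If $m\equiv i\in\{1,2,3\}$, put $i(s,m)=i$ and $K_{s,m}=C_i^*(s)$. Otherwise put $i(s,m)=1$ and $K_{s,m}=C_1(s,m)$. From now on we identify subsets of $G$ with their indicator functions.

**Lemma 2.2.** *Fix $s$. If $\nu:G\to\mathbb Z$ satisfies $(K_{s,m}-B_{i(s,m)})*\nu=0$ for all $m$, then $p_s^2$ divides $\sum\nu$.*

*Proof.* Push forward to the plane $(v_s,z_s)$. The image of $K_{s,m}-B_{i(s,m)}$ is a positive multiple of $1_{\{v=mz\}}-1_{\{z=0\}}$. A nontrivial character of this plane is trivial on exactly one line through the origin. So the Fourier transform of at least one of these differences is nonzero at that character. The image of $\nu$ is therefore constant. ∎

## 3. Proof of Theorem 1

### Two tools

The first lemma is a form of the classical criterion for bounded remainder step functions (see [Or]). Intervals are half-open.

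**Lemma 3.1.** *Let $\beta>0$ be irrational, and let $A,A'\subset\mathbb R/N\mathbb Z$ be finite unions of intervals with equal measure. Suppose the jumps of $1_A-1_{A'}$ sum to zero on each coset of $\beta\mathbb Z$. Then $A$ can be cut into finitely many intervals which, translated by multiples of $\beta$, partition $A'$.*

*Proof.* The derivative of $1_A-1_{A'}$ equals $\nu*(\delta_0-\delta_\beta)$ for a finitely supported integer measure $\nu$. Hence $1_A-1_{A'}=\nu*1_{[0,\beta)}+m$ with $m\in\mathbb Z$, where $1_{[0,\beta)}$ is periodized. Integrating gives $\beta\sum\nu+mN=0$, so $\sum\nu=m=0$. Thus $\nu$ is the derivative of an integer step function $h\ge0$, and
$$h(x)=h(x-\beta)+1_A(x)-1_{A'}(x).$$

Along each orbit of $\beta$, regard $h$ as the length of a queue, with arrivals at $A$ and departures at $A'$. Serving in order of arrival matches $x\in A$ to the $(h(x-\beta)+1)$th point of $A'$ in the sequence $x,x+\beta,\dots$. This is a bijection $A\to A'$. Visits to a nonempty $A'$ have bounded gaps, so the waiting time is a bounded step function. ∎

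The second tool is the familiar jigsaw device. Work in the plane or in a flat torus, and let $A$ be a finite union of axis-parallel rectangles. Interiors and exteriors refer to closures.

A *move* for $A$ is a finitely supported function $c$ with values in $\{0,\pm1\}$ and sum zero, which equals $-1$ only at interior points of $A$ and $+1$ only at exterior points. Take finitely many moves $c_k$ with disjoint supports. Choose rectangles $R_k=[0,w_k)\times[0,h_k)$ with $w_k$ strictly increasing and $h_k$ strictly decreasing. If the rectangles are small enough, then $1_A+\sum_k c_k*1_{R_k}$ is the indicator of a set $A'$. We call this *cutting keys*.

**Lemma 3.2.** *If the $R_k$ are small enough, then the counting measure $\mu$ of any periodic tiling by $A'$ satisfies $c_k*\mu=0$ for all $k$. On a torus this holds for every tiling.*

*Proof.* The set $A'$ is $A$ with some small holes removed and some small islands added. Each hole is surrounded by its own tile. So a component of the interior of another tile that meets the hole lies inside it.

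Only islands are small enough for this, and no $R_j$ fits in $R_k$ for $j\ne k$. Hence a hole of shape $R_k$ coincides with an island of that shape. Two tiles cannot share a hole. Therefore $c_k^-*\mu\le c_k^+*\mu$. Both sides have the same mass per period, so they are equal. ∎

### Step 1: two tori

Let $\alpha=\sqrt2$. Let $M_1$ be the identity and let $M_2(x,y)=(x+\alpha y,y)$. The lattice $L_s=NM_s\mathbb Z^2$ is generated by $\mathbf e$ and $\mathbf b_s$, where
$$\mathbf e=(N,0),\qquad \mathbf b_1=(0,N),\qquad \mathbf b_2=(N\alpha,N).$$
The map $M_s$ embeds $G$ in the torus $\mathbb R^2/L_s$, and $[0,1)^2$ is a fundamental domain for $M_s\mathbb Z^2$.

Divide $[0,1)^2$ into three horizontal slabs, numbered $1,2,3$. We will define maps $\mathbf F_s$ from $[0,1)^2$ to subsets of $G$, each constant on the pieces of a finite partition into rectangles. On slab $i$, the values of $\mathbf F_s$ will be among the sets listed in Lemma 2.1 for $(i,s)$. Put
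$$A_s=\{M_sg+\omega:\ \omega\in[0,1)^2,\ g\in\mathbf F_s(\omega)\}\subset\mathbb R^2/L_s.$$
This set has area $N$. By Lemma 2.1, its translates by $M_sS_s$ tile a union of horizontal strips. The strips for $s=1$ and $s=2$ lift to complementary subsets of the plane. Consequently:

$$\text{any set that projects bijectively onto both }A_1\text{ and }A_2\text{ tiles the plane.}\tag{3.1}$$

To construct such a set we apply Lemma 3.1, with $\beta=N\alpha$, to the horizontal cross-sections of $A_1$ and $A_2$. We must first make their jumps agree.

### Step 2: matching the jumps

Fix a slab $i$, and write $B=B_i$ and $B(\pi)=B_i(\pi)$. Let $H=N\mathbb Z+N\alpha\mathbb Z$, a dense subgroup of $\mathbb R$.

For a height $\eta$ in the slab, consider the $N$ cross-sections at heights $n+\eta$, $0\le n<N$. We record their jumps modulo $H$ as a finitely supported integer function on $(\mathbb R/H)\times\mathbb Z/N$, a group containing $G$. Let $T^a$ denote horizontal translation by $a$. Let $\sigma$ be the operator that translates row $n$ by $n\alpha$.

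Suppose $\mathbf F_s(\cdot,\eta)$ equals $F_k$ on disjoint intervals $[a_k,b_k)$ and equals $B$ elsewhere. Put
$$J_s=(1-T^1)B+\sum_k(T^{a_k}-T^{b_k})(F_k-B).\tag{3.2}$$
The jumps of $A_1$ are $J_1$, and those of $A_2$ are $\sigma J_2$. We need $J_1=\sigma J_2$.

Let $\mathcal T$ be the group generated by all $T^a(B(\pi)-B)$. Let $\mathcal T_0$ be generated by all $(T^a-T^b)(B(\pi)-B)$, and write $\equiv$ for congruence modulo $\mathcal T_0$. Horizontal translations act trivially on $\mathcal T/\mathcal T_0$. Call $\zeta\in\mathcal T$ *good* if $\phi\equiv\sigma\phi\equiv\zeta$ for some $\phi$. The good elements form a group containing $\mathcal T_0$.

**Claim.** *$(1-T^1)B$ is good.*

Let $U_j$ be the horizontal translation that increases $u_j$ by one and fixes the other residues. The set $B$ is invariant in the coordinates $t$ and $v$, so $T^1B=U_1U_2U_3B$. By telescoping, it suffices to show that each $(1-U_j)B$ is good.

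Write $U=U_j$ and $r=r_j$. Let $D_y$ be the part of $B$ with $y_j=y$, translated so that $u_j=0$. Then $B=\sum_yU^yD_y$, and each sum $\sum_yU^{\pi_j(y)}D_y$ is one of the sets $B(\pi)$. Put $\zeta_y=(1-U)D_y$. Comparing two permutations that differ by exchanging the values $0$ and $1$ shows that $\zeta_y-\zeta_0\in\mathcal T$.

Since $\sum_{k=0}^{r-1}U^k$ annihilates every $\zeta_y$, we have $r(\zeta_y-\zeta_0)\equiv0$, and also
$$(1-U)B=\sum_yU^y(\zeta_y-\zeta_0)\equiv\sum_{y=1}^{(r-1)/2}(\zeta_y+\zeta_{-y}-2\zeta_0).$$

Let $W=\sum_{k=0}^{N/r-1}T^{kr\alpha}$. The rows occurring in $\zeta_y$ are congruent to $y$ modulo $r$, so $\sigma W\zeta_y=T^{y\alpha}W\zeta_y$. Hence the element
$$\phi=W\bigl[T^{-y\alpha}(\zeta_y-\zeta_0)+(\zeta_{-y}-\zeta_0)\bigr]$$
satisfies
$$\sigma\phi=W\bigl[(\zeta_y-\zeta_0)+T^{-y\alpha}(\zeta_{-y}-\zeta_0)\bigr].$$
Both are congruent to $(N/r)(\zeta_y+\zeta_{-y}-2\zeta_0)$. Since $N/r$ is invertible modulo $r$, the element $\zeta_y+\zeta_{-y}-2\zeta_0$ is good. This proves the claim.

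Now choose $\phi$ with $\phi\equiv\sigma\phi\equiv(1-T^1)B$. Each of $\phi$ and $\sigma\phi$ has the form (3.2), with every $F_k$ among the sets $B(\pi)$. The numbers $a_k,b_k$ matter only modulo $H$, so we can arrange
$$0<a_1<b_1<a_2<b_2<\dots<1/2.$$
These expressions define $\mathbf F_2$ and $\mathbf F_1$ on slab $i$, with $J_2=\phi$ and $J_1=\sigma\phi$. Corresponding cross-sections of $A_1$ and $A_2$ have equal measure, because all the sets $B(\pi)$ have the same row counts.

### Step 3: keys on the tori

For each pair $(s,m)$, let $i=i(s,m)$. Choose a small rectangle in the interior of the right half of slab $i$, with width in $H$. On it, change
$$\mathbf F_s\ \text{ from }B_i\text{ to }K_{s,m},\qquad \mathbf F_{3-s}\ \text{ from }B_i\text{ to }C_i(s,1).$$
Choose the eight rectangles disjoint, with sizes such that Lemma 3.2 applies on both tori.

The jumps modulo $H$ are unchanged, since the widths lie in $H$. Cross-sections still have equal measure, since $K_{s,m}$ and $C_i(s,1)$ have the same row counts. From now on, $A_s$ denotes the modified set.

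*The set $A_s$ does not tile $\mathbb R^2/L_s$.* Indeed, a tiling would have $N^2/N=N$ tiles. By Lemma 3.2, its counting measure is annihilated by $M_s(K_{s,m}-B_{i(s,m)})$ for all $m$. Applying Lemma 2.2 on each coset of $M_sG$ gives $p_s^2\mid N$, which is false.

### Step 4: the planar tile

Apply Lemma 3.1 to the cross-sections of $A_1$ and $A_2$ at each height $y\in[0,N)$. Only finitely many pairs of cross-sections occur. If a piece $I$ of the first is matched with $I-kN\alpha$ in the second, place a lift of $I$ in the plane at height $y+kN$. This produces a finite union of rectangles $\Omega_0$ that projects bijectively onto both $A_1$ and $A_2$.

Choose coprime positive integers $n_1,n_2$ with each $n_j\alpha$ very close to an integer $m_j$. This is possible by choosing $n_1$ first and then $n_2\equiv1\pmod{n_1}$. Put $\mathbf h_j=(n_j\alpha-m_j)\mathbf e$. Choose points $w_0,w_1,w_2$ such that they and the points $w_j+\mathbf h_j$ are interior to $\Omega_0$. Put
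$$c_0=\delta_{w_0+\mathbf e}-\delta_{w_0},\qquad c_j=\delta_{w_j+n_j\mathbf b_2}+\delta_{w_j-n_j\mathbf b_1}-\delta_{w_j}-\delta_{w_j+\mathbf h_j}\quad(j=1,2).$$

These are moves, because a nonzero $L_s$-translate of an interior point of $\Omega_0$ is exterior. For generic $w_j$ their supports are disjoint. Each of them projects to zero on both tori. Cut keys for them and call the result $\Omega$. It still projects bijectively onto $A_1$ and $A_2$, so it tiles the plane by (3.1).

Suppose $\Omega$ has a periodic tiling, with counting measure $\mu$. Let $L$ be the lattice of all its periods. By Lemma 3.2,
$$\mathbf e\in L,\qquad \Delta_{n_j\mathbf b_1}*\Delta_{n_j\mathbf b_2}*\mu=0\quad(j=1,2).$$
The vector $\mathbf b_2-\mathbf b_1=\alpha\mathbf e$ has infinite order modulo $L$. So for some $s$, the vector $\mathbf b_{3-s}$ has infinite order modulo $L$.

On $\mathbb R^2/L$, the measure $\Delta_{n_j\mathbf b_s}*\mu$ is finitely supported and invariant under $n_j\mathbf b_{3-s}$, so it vanishes. Since $n_1,n_2$ are coprime, $\mathbf b_s\in L$. Thus $L_s\subset L$, and the tiling descends to a tiling of $\mathbb R^2/L_s$ by $A_s$. This contradicts Step 3 and proves Theorem 1. ∎

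## 4. Integer measures with a compactly supported annihilator

We turn to Theorem 2. For each closed subgroup $U$ of $\mathbb R^d$ we shall prove a dichotomy. Either $\widehat{1_\Omega}$ vanishes on the generic part of $U^\perp$, or the tiling satisfies a difference equation modulo $U$. This yields finitely many subgroups along which the tiling has positive density. We then find one lattice compatible with all of them.

This section produces the difference equations.

**Lemma 4.1.** *Given $a\ge0$ and $r>0$, there is $\rho$ with the following property. For every abelian group $P$, homomorphism $\pi:P\to\mathbb R^a$ and finite $Y\subset P$, there are finite sets $S'\subset S\subset P$ such that $|S'|>\frac34|S|$, $\operatorname{diam}\pi(S)\le\rho$, and*
$$x,t\in S',\quad y\in Y,\quad |\pi(x+y-t)|\le r\quad\Longrightarrow\quad x+y\in S.$$

*Proof.* Choose $\rho>2r$ with $(1-2r/\rho)^a>7/8$. Take a large box $\Psi$ in the group generated by $Y$, so that $\Psi'=\{x\in\Psi:x+Y\subset\Psi\}$ has more than $\frac78|\Psi|$ elements. For $z\in\mathbb R^a$ put
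$$S_z=\{x\in\Psi:|\pi x-z|\le\rho/2\},\qquad S'_z=\{x\in\Psi':|\pi x-z|\le\rho/2-r\}.$$
Then $\int|S_z'|\,dz>\frac34\int|S_z|\,dz$, so some $z$ works. ∎

**Lemma 4.2.** *Let $\Gamma$ be a torsion-free abelian group and $\pi:\Gamma\to\mathbb R^a$ a homomorphism. Put $\Gamma_R=\{x:|\pi x|\le R\}$. Let $\mathcal F$ be a translation-invariant family of functions $\Gamma\to\mathbb Z$ with*
$$N_R:=\sup_{F\in\mathcal F}\sum_{\Gamma_R}|F|<\infty\quad\text{for all }R.$$
*Then at least one of the following holds.*

*(a) Some product $\Delta_{v_1}*\dots*\Delta_{v_n}$ with all $\pi(v_i)\ne0$ annihilates $\mathcal F$.*

*(b) For every $R>0$, $\delta_0$ lies in the closed real span of the restrictions of $\mathcal F$ in $\ell^2(\Gamma_R)$.*

*Proof.* Suppose (b) fails for $R$. Then some nonzero real $h\in\ell^2(\Gamma_R)$ is orthogonal to $\mathcal F$, and so are all its translates.

*A finitely supported annihilator.* We use the integrality of determinants, as in Lück's approximation theorem [Lü]. Let $3\alpha=\int_{\widehat\Gamma}\min(1,|\hat h|^2)>0$. Let $h'$ be a finitely supported truncation of $h$ with $\|h-h'\|_2\le\varepsilon$, and put $\theta=\min(1,|\widehat{h'}|^2)$. For small $\varepsilon$ we have $\int\theta\ge2\alpha$.

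Apply Lemma 4.1 with $r=R$ and $Y=\operatorname{supp}h'$. Put $N=N_{\rho+R}$, which does not depend on $\varepsilon$. For $u\in\mathbb R^{S'}$, the function $h'*u$ is supported in $S$. For $F\in\mathcal F$,
$$|\langle F,h'*u\rangle|=|\langle F,(h'-h)*u\rangle|\le N\|(h'-h)*u\|_\infty\le N\varepsilon\|u\|_2.$$

The quadratic form $\int\theta|\hat u|^2$ on $\mathbb R^{S'}$ is at most $\|h'*u\|_2^2$. Its eigenvalues lie in $[0,1]$ and its trace is at least $2\alpha|S'|$. So at least $\alpha|S'|$ of its eigenvalues are at least $\alpha$. Convolving their eigenspaces with $h'$ gives a subspace $E\subset\mathbb R^S$ with $\dim E\ge\alpha|S|/2$. The projection of each $F|_S$ to $E$ has norm at most $N\varepsilon/\sqrt\alpha$.

Let $A$ be a square matrix whose rows have the form $F|_S$. Stretch $E$ by the factor $\sqrt\alpha/\varepsilon$ and fix $E^\perp$. The rows still have norm at most $2N$, so Hadamard's inequality gives
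$$|\det A|\le\bigl(2N(\varepsilon/\sqrt\alpha)^{\alpha/2}\bigr)^{|S|}.$$
For small $\varepsilon$ this is less than $1$, so the integer $\det A$ is zero. Thus the vectors $F|_S$ do not span $\mathbb Q^S$. Hence some nonzero $c\in\mathbb Z[\Gamma]$ annihilates $\mathcal F$.

*Dilation.* This step is the argument of Kari and Szabados [KS]; see also [Bh]. Write $c=\sum_{i=0}^nc_i\delta_{u_i}$ with distinct $u_i$ and $c_0\ne0$. Put $c^{(q)}=\sum c_i\delta_{qu_i}$.

For a prime $p>N_0\|c\|_1$, we have $c^{(p)}*F\equiv c^{*p}*F=0\pmod p$ and $|c^{(p)}*F|<p$. So $c^{(p)}$ annihilates $\mathcal F$. Iterating, so does $c^{(1+jM)}$ for every $j\ge0$, where $M=(N_0\|c\|_1)!$.

Therefore $\sum_ic_i\delta_{u_i}*Q(\delta_{Mu_i})$ annihilates $\mathcal F$ for every polynomial $Q$ over $\mathbb Z[\Gamma]$. Taking $Q(t)=\prod_{i\ge1}(t-\delta_{Mu_i})$ shows that the product of the $\Delta_{v_i}$ annihilates $\mathcal F$, where $v_i=M(u_i-u_0)\neq0$.

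Factors with $\pi(v_i)=0$ can be removed, because a $v_i$-periodic function that is summable on the fibres of $\pi$ is zero. ∎

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $T_M$ be the $M$-torsion subgroup of $\mathbb T^b$.

**Proposition 4.3.** *Let $G$ be an atomic measure on $\mathbb R^a\times\mathbb T^b$ with integer masses, such that $|G|$ is translation bounded. Let $g$ be a bounded function with compact support and $g*G=0$. Put*
$$\mathcal N=\{n\in\mathbb Z^b:\hat g(\cdot,n)\not\equiv0\}.$$
*Then for some $M\ge1$ at least one of the following holds.*

*(i) $\mathcal N\cap M\mathbb Z^b$ lies in a finite, possibly empty, union of subgroups of infinite index.*

*(ii) $1_{T_M}*\Delta_{v_1}*\dots*\Delta_{v_k}*G=0$ for some elements $v_i$ of infinite order.*

*Proof.* We use an ultrapower to handle torsion of unbounded order. Fix a nonprincipal ultrafilter on $\mathbb N$, and identify sequences that agree on a member of it. Let $Q$ be the group of sequences in $\mathbb T^b$, and let ${}^*\mathbb C$ be the field of sequences in $\mathbb C$. Let $P$ be the group of bounded sequences in $\mathbb R^a$, with limit map $\pi$. The torsion subgroup of $Q$ is $T=\bigcup_MT_M$.

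For any sequence $z=(z_j)$ in $\mathbb R^a\times\mathbb T^b$, define $G^z$ on $P\times Q$ by
$$G^z(x)=\lim_jG(\{z_j+x_j\}).$$
These functions form a translation-invariant family. They have uniformly bounded $\ell^1$ norm over $|\pi|\le R$, because distinct points have distinct $j$th terms for almost all $j$. Apply Lemma 4.2 to their pushforwards to $\Gamma=P\times Q/T$.

*Case (a).* Lift the product of differences to a product $D=(D_j)$ on $P\times Q$. We may assume that every vector occurring in every $D_j$ has nonzero $\mathbb R^a$-component.

If (ii) fails, then for each $j$ there is $z_j$ with $(D_j*G)(z_j+T_{j!})\ne0$. These integers are bounded, and they are sums of boundedly many nonzero terms. So $D*G^z$ has nonzero sum on the subgroup of sequences $(t_j)$ with $t_j\in T_{j!}$. But this subgroup contains $T$, and $D*G^z$ has sum zero on every coset of $T$. Hence (ii) holds.

*Case (b).* Let $g$ be supported over the ball of radius $r/2$, and take $\rho$ from Lemma 4.1. Choose a finite real combination $\Phi$ of the $G^z$ whose pushforward is at squared distance less than $1/2$ from $\delta_0$ in $\ell^2(\Gamma_\rho)$. Regard $\Phi$ as a function $P\to\mathbb C[Q]$. Apply Lemma 4.1 to the finite set
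$$Y=\{y\in P:|\pi y|\le\rho+r,\ \Phi(-y)\ne0\},$$
and form the matrix $\mathbf M=(\Phi(x-s))_{x,s\in S}$.

By Plancherel, some character $\chi$ of $Q/T$ satisfies
$$\sum_{|\pi y|\le\rho}|\chi(\Phi(y))-\delta_0(y)|^2<1/2.$$
Then $\dim\ker\chi(\mathbf M)\le\|\chi(\mathbf M)-I\|_{HS}^2<|S|/2$. So $\mathbf M$ has a minor $\sum_i c_i\delta_{t_i}\in\mathbb C[Q]$, of order greater than $|S|/2$, whose image in $\mathbb C[Q/T]$ is nonzero.

For $n\in\mathbb Z^b$ and $t\in Q$, put $\chi_n(t)=(e^{-2\pi i n\cdot t_j})_j\in{}^*\mathbb C$. Fix $n\in\mathcal N$. The $n$th Fourier coefficient $g_n$ of $g$ along $\mathbb T^b$ is a nonzero function in $L^2(\mathbb R^a)$. Its autocorrelation $\gamma$ is continuous and supported in the ball of radius $r$.

Distinct translates of $g_n$ are linearly independent, so the Gram matrix $(\gamma(s-t))$ is invertible for every finite set of points. The same holds for the termwise extension $\gamma:P\to{}^*\mathbb C$. The equation $g*G=0$ gives
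$$\sum_{s\in P}\chi_n(\Phi(x-s))\,\gamma(s-t)=0.$$

For $x,t\in S'$, only terms with $s\in S$ contribute, by Lemma 4.1. Thus the rows of $\chi_n(\mathbf M)$ indexed by $S'$ annihilate $|S'|$ independent vectors. Hence
$$\operatorname{rank}\chi_n(\mathbf M)\le2(|S|-|S'|)<|S|/2,$$
and consequently
$$\sum_ic_i\chi_n(t_i)=0\qquad(n\in\mathcal N).\tag{4.1}$$

Restrict $n$ to $M\mathbb Z^b$, where $M$ kills those differences $t_i-t_{i'}$ that are torsion. After merging terms, (4.1) is a nonempty sum in which all $c_i\ne0$ and the $t_i$ are distinct modulo $T$.

We now use the unit equation theorem [ESS], as Liu [Liu] did for unions of lattices. It states that, over a field of characteristic zero, an equation $\sum c_ih_i=0$ with the $h_i$ in a finitely generated multiplicative group has only finitely many solutions without vanishing proper subsums, up to a common factor.

Apply it to the minimal vanishing subsums of (4.1). For each $n\in\mathcal N\cap M\mathbb Z^b$, some $\chi_n(t_i-t_{i'})$ with $i\ne i'$ then belongs to a fixed finite set. Since $t_i-t_{i'}\notin T$, the kernel of $n\mapsto\chi_n(t_i-t_{i'})$ has infinite index. So $\mathcal N\cap M\mathbb Z^b$ is covered by finitely many cosets of subgroups of infinite index. A coset not containing $0$ misses $M\mathbb Z^b$ when $M$ is sufficiently divisible. This proves (i). ∎

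## 5. A dichotomy for every closed subgroup

Suppose $\Omega$ $k$-tiles. We may take $\Omega$ Borel; put $f=1_\Omega$.

The counting measures of the $k$-tilings are uniformly translation bounded, by comparison of volumes. They form a vaguely compact, translation-invariant set. Choose a minimal nonempty closed invariant subset, an invariant probability measure $\mathbb P$ on it, and an element $\mu$ of it.

By the Bochner–Schwartz theorem, there is a positive tempered measure $\sigma$ with
$$\int|\varphi*\nu(0)|^2\,d\mathbb P(\nu)=\int|\hat\varphi|^2\,d\sigma\qquad(\varphi\in C_c^\infty).$$
Let $\Sigma=\operatorname{supp}\sigma$. By minimality, $\mathbb P$ has full support and $\mu$ has dense orbit. Hence, for every compactly supported finite measure $\kappa$,
$$\kappa*\mu=0\iff\hat\kappa=0\text{ on }\Sigma.\tag{5.1}$$

For a closed subgroup $U\subset\mathbb R^d$, let $U^0$ be its identity component and $\mathbb RU$ its linear span. Put
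$$\mathbb QU=\bigcup_M\tfrac1MU,\qquad U^\perp=\{\xi:\xi\cdot U\subset\mathbb Z\},\qquad U[v]=\overline{U+\mathbb Zv}.$$
The *height* of $U$ is $\dim U^0+\dim\mathbb RU\le 2d$. An inclusion of closed subgroups increases the height unless it has finite index. In particular, $U[v]$ is higher than $U$ when $v\notin\mathbb QU$.

A *$U$-generic set* is a set
$$\mathcal O(U,M,S)=\{\xi\in(\tfrac1MU)^\perp:\ \xi\cdot v\notin\mathbb Z\text{ for all }v\in S\},$$
where $M\ge1$ and $S$ is a finite set disjoint from $\mathbb QU$. Call $U$ *silent* if $\hat f$ vanishes on some $U$-generic set.

**Proposition 5.1.** *Suppose $U\ne\mathbb R^d$ is not silent. Then there are $M\ge1$, vectors $v_1,\dots,v_n\notin\mathbb QU$, and a compactly supported finite measure $\kappa$ on $\frac1MU$ with $\hat\kappa(0)\ne0$, such that*
$$\kappa*\Delta_{v_1}*\dots*\Delta_{v_n}*\mu=0.$$
*In particular, by (5.1), $\Sigma$ misses a $U$-generic set.*

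*Proof.* We use induction on the height. The idea is to convolve $\mu$ with a slice of the tile. This gives an integer measure on a quotient group, where Proposition 4.3 applies.

*A finite tree.* We build a tree of closed subgroups $W$, each contained in some $\frac1MU$, with root $\{0\}$. A node of the same height as $U$ is called *terminal*. For any other node $W$, induction provides a set $\mathcal O_W=\mathcal O(W,M_W,S_W)$ such that
$$\hat f=0\text{ on }\mathcal O_W\qquad\text{or}\qquad\Sigma\cap\mathcal O_W=\emptyset.\tag{5.2}$$
The children of $W$ are the groups $W[v]$ with $v\in S_W\cap\mathbb QU$. Heights increase, so the tree is finite.

Choose $U^+=\frac1MU$ containing all the nodes, all the groups $\frac1{M_W}W$, and all the sets $S_W\cap\mathbb QU$. Put $W^+=U^+$ for terminal nodes, and $W^+=\frac1{M_W}W$ for the others. Let $\alpha_W$ be the sum of the Dirac masses on a set of representatives of $W^+/W$. Then $\hat\alpha_W$ vanishes on $W^\perp\setminus(W^+)^\perp$ and is a positive constant on $(U^+)^\perp$.

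Let $p$ be the convolution of all the $\alpha_W$, all the $\Delta_v$ with $v\in\bigcup_W S_W\setminus\mathbb QU$, and one further $\Delta_v$ with $v\notin\mathbb QU$. Then $\hat p(0)=0$. The subset of $(U^+)^\perp$ where $\hat p\neq0$ is $U$-generic, so
$$\hat p\hat f\not\equiv0\text{ on }(U^+)^\perp.\tag{5.3}$$

Put $\Sigma'=\{\xi\in\Sigma\setminus(U^+)^\perp:\hat p(\xi)\ne0\}$. We claim that
$$\hat p\hat f=0\text{ on }\xi+(U^+)^\perp\quad\text{for every }\xi\in\Sigma'.\tag{5.4}$$

Take a highest node $W$ with $\xi\in W^\perp$. Since $\hat\alpha_W(\xi)\ne0$, we have $\xi\in(W^+)^\perp$, so $W$ is not terminal. Also $\xi\cdot v\notin\mathbb Z$ for every $v\in S_W$. This follows from the choice of $W$ when $v\in\mathbb QU$, and from $\hat p(\xi)\ne0$ otherwise. So $\xi\in\Sigma\cap\mathcal O_W$, and (5.2) shows that $\hat f=0$ on $\mathcal O_W$. For $\eta\in(U^+)^\perp$, the choice of $U^+$ implies that either $\hat p(\xi+\eta)=0$ or $\xi+\eta\in\mathcal O_W$. This proves (5.4).

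*A slice.* Let $m$ be Haar measure on $U^+$. For $x\in\mathbb R^d$ define a measure on $U^+$ by
$$d\kappa_x(u)=(p*f)(x+u)\,dm(u).$$
For fixed $\xi$, the function $e^{-2\pi i\xi\cdot x}\hat\kappa_x(\xi)$ is integrable on $\mathbb R^d/U^+$, with Fourier transform $\eta\mapsto(\hat p\hat f)(\xi+\eta)$.

By (5.3), $\hat\kappa_x(0)\ne0$ for a set of $x$ of positive measure. By (5.4), for almost every $x$ the function $\hat\kappa_x$ vanishes on a countable dense subset of $\Sigma'$, and hence on $\Sigma'$. Fix $\kappa_0=\kappa_x$ with both properties.

For $u\in U^+$, the transform of $\Delta_u*\kappa_0*p$ vanishes on $\Sigma$. By (5.1), the measure $\nu=\kappa_0*p*\mu$ is therefore $U^+$-invariant. It is carried by countably many cosets of $U^+$. On each of them it has an integer-valued density, because $f$, $p$ and $\mu$ are integer-valued. By invariance, that density is constant.

These constants define an integer atomic measure $G$ on $\mathbb R^d/U^+\cong\mathbb R^a\times\mathbb T^b$. It is translation bounded because $\nu$ is. Since $f*\nu=\kappa_0*p*k=0$, the periodization $g=f*m$ satisfies $g*G=0$. Moreover, $\hat g$ is the restriction of $\hat f$ to $(U^+)^\perp$.

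Apply Proposition 4.3. A subgroup of infinite index in $\mathbb Z^b$ lies in
$$\{n:n\cdot h=0\}=\{n:n\cdot\sqrt2h\in\mathbb Z\}$$
for some nonzero integer vector $h$. So alternative (i) would make $U$ silent, and (ii) must hold. Elements of infinite order in $\mathbb R^d/U^+$ lift to vectors outside $\mathbb QU$, and torsion elements lift into $\mathbb QU$. Lift (ii) to $\mathbb R^d$, and combine the torsion sum, the $\alpha_W$ and $\kappa_0$ into one measure $\kappa$. This gives the assertion. ∎

## 6. Tight subgroups

Consider finite sets $A_R\subset\mathbb R^d$, indexed by an infinite set of positive integers $R$. Implied constants below do not depend on $R$. Call the family *large* if $A_R$ lies within $O(R)$ of the origin, has $O(1)$ points in each unit ball, and has $\gg R^d$ points. A *refinement* is a large family obtained by passing to subsets and to a subsequence.

Let $U$ be a closed subgroup with $m=\dim\mathbb RU$. Each coset of $U$ contains $O(R^m)$ points of $A_R$. Call $U$ *tight* if $A_R$ meets only $O(R^{d-m})$ cosets of $U$.

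Tightness persists under refinement, and under enlarging $U$ within $\mathbb RU$. If $U$ is tight, we can discard sparsely occupied cosets, so that every occupied coset contains $\gg R^m$ points.

**Lemma 6.1.** *Let $A_R\subset\operatorname{supp}\mu\cap\{|x|\le R\}$ be large, and let $U\ne\mathbb R^d$ be tight and not silent. Then, for some $v\notin\mathbb RU$, the group $U+\mathbb Zv$ is tight for a refinement.*

*Proof.* Take $\kappa$, the $v_i$ and $U^+=\frac1MU$ from Proposition 5.1, and let $D=\Delta_{v_1}*\dots*\Delta_{v_n}$. Changing signs, we may assume that all the $v_i$ are positive in some ordering of the torsion-free group $\mathbb R^d/\mathbb QU$. Then $v_J=\sum_{i\in J}v_i\notin\mathbb QU$ for every nonempty $J$.

Choose a Schwartz function $w\ge0$ with $\hat w$ compactly supported and $w(x)\ge1$ for $|x|\le2$. Put $w_R=R^{-m}w(\cdot/R)$ and
$$\phi(x)=\int_{x+U^+}w_R(x-\lambda)\,d\mu(\lambda).$$

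For large $R$, $\hat\kappa$ has no zero on the support of $\hat w_R$, so $w_R=\psi*\kappa$ with $\psi$ Schwartz. The restriction of $D*\mu$ to any coset of $U^+$ is annihilated by $\kappa$, and hence by $w_R$. Thus $D*\phi=0$. Since $\Delta_v$ divides $\Delta_{jv}$ and $\phi\ge0$, it follows that
$$\phi(x)\le\sum_{J\ne\emptyset}\phi(x+jv_J)\qquad(j\in\mathbb Z).$$

After refinement, $\phi\gg1$ on $A_R$. Sum the inequality over $1\le j\le R$ and refine again. We obtain a single $v=v_J$ such that
$$\sum_{j=1}^R\phi(x+jv)\gg R\qquad(x\in A_R).$$

On an $m$-dimensional affine subspace, $\mu$ has mass $O(t^m)$ in balls of radius $t\ge1$. So the contribution to $\phi(x)$ from $|x-\lambda|>KR$ tends to zero uniformly as $K\to\infty$. The cosets $x+jv+U^+$ are distinct. Hence, for every $x\in A_R$, the coset $x+U^++\mathbb Zv$ has $\mu$-mass $\gg R^{m+1}$ within $O(R)$ of the origin.

This forces $v\notin\mathbb RU$. It also shows that there are only $O(R^{d-m-1})$ such cosets. Since $U$ has finite index in $U^+$, the group $U+\mathbb Zv$ is tight. ∎

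The next result uses the Furstenberg–Katznelson theorem [FK]. Given a finite $Q\subset\mathbb Z^n$ and $\delta>0$, every subset of density at least $\delta$ in a sufficiently large cube contains a set $b+qQ$ with $q$ a positive integer.

**Proposition 6.2.** *Let $\mathcal U$ be a finite family of closed subgroups, all tight for one large family. Suppose that, for some basis $e_1,\dots,e_d$, it contains the groups*
$$C_j=\mathbb Re_1+\dots+\mathbb Re_{j-1}+\mathbb Ze_j\qquad(1\le j\le d).$$
*Then there is a lattice $L$ such that $L\cap U$ spans $\mathbb RU$ for every $U\in\mathcal U$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Let $\pi:\mathbb R^d\to\mathbb R^{d-1}$ be linear with kernel $\mathbb Re_1$.

*Projection.* Refine so that each occupied coset of $\mathbb Ze_1$ has $\gg R$ points. The preimage of a unit ball contains $O(R)$ points of $A_R$, so the family $\pi(A_R)$ is large.

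For $U\in\mathcal U$ put $U'=U+\mathbb Ze_1$, $\bar U=\pi(U)$, $m=\dim\mathbb RU$ and $\bar m=\dim\mathbb R\bar U$. We claim that $\bar U$ is closed and that
$$A_R\text{ meets }O(R^{d-1-\bar m})\text{ cosets of }U'.\tag{6.1}$$

If $e_1\in\mathbb QU$, then $\mathbb Re_1$ has compact image modulo $U$, and $\bar m=m-1$. Both assertions follow.

If $e_1\notin\mathbb QU$, each occupied coset of $U'$ contains $\gg R$ occupied cosets of $U$. So $O(R^{d-m-1})$ cosets of $U'$ are occupied. This forces $e_1\notin\mathbb RU$, since otherwise $|A_R|=O(R^{d-1})$. Thus $\pi$ is injective on $\mathbb RU$ and $\bar m=m$. Again both assertions follow.

In particular, each $\bar U$ is tight for $\pi(A_R)$. By induction there is a lattice $\bar L\subset\mathbb R^{d-1}$ such that $K_U=\bar L\cap\bar U$ spans $\mathbb R\bar U$ for all $U$. Let $\mathcal K\subset\bar L\setminus\{0\}$ be a finite set containing bases of $\bar L$ and of every $K_U$.

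*Weights.* There are finitely supported functions $\omega_u:\bar L\to\mathbb Q$, additive in $u\in\bar L$, such that for every $u\in\mathcal K$,
$$\sum_n\omega_u(n)\,n=u,\qquad\text{and }\omega_u\text{ sums to zero on each coset of }\mathbb Zu.\tag{6.2}$$

To see this, take $\beta_0\in C_c^\infty$ whose $\bar L$-translates sum to $1$. Let $\beta$ be its convolution with the uniform probability measures on all the segments $[0,u]$, $u\in\mathcal K$. Put $\omega_u(n)=-\partial_u\beta(n)$. For $u\in\mathcal K$ this equals $\beta_u(n-u)-\beta_u(n)$, where $\beta_u$ omits the factor for $u$. Hence (6.2) holds. On a fixed finite support, (6.2) is a rational linear system. It has a real solution, so it has a rational one.

Let $Q\subset\bar L$ be a finite set containing all the supports.

*A grid.* Fix a small $\varepsilon>0$. Apply the pigeonhole principle in $\mathbb R^{d-1}/\bar L$. We obtain points $x_R$, sets $B_R\subset\bar L$ of size $\gg R^{d-1}$ and diameter $O(R)$, and maps $\psi:B_R\to A_R$ with
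$$|\pi\psi(b)-b-x_R|\le\varepsilon.$$

For $U\in\mathcal U$, call $b,b'$ equivalent if $b-b'\in K_U$ and $\psi(b)-\psi(b')\in U'$. The second condition alone puts $b-b'$ within $2\varepsilon$ of $\bar U$, and hence in one of finitely many cosets of $K_U$. By (6.1), there are $O(R^{d-1-\bar m})$ equivalence classes.

Discard the small classes, so that each remaining class has $\gg R^{\bar m}$ elements. Each coset of $K_U$ then contains $O(1)$ classes; keep only the largest. After doing this for every $U$, we still have $|B_R|\gg R^{d-1}$, and
$$b-b'\in K_U\ \Longrightarrow\ \psi(b)-\psi(b')\in U'.\tag{6.3}$$
For large $R$, the Furstenberg–Katznelson theorem gives $b+qQ\subset B_R$.

*The lattice.* Define a linear map $T:\mathbb R^{d-1}\to\mathbb R^d$ by
$$Tu=\sum_{n\in Q}\omega_u(n)\,\psi(b+qn)\qquad(u\in\bar L).$$
By (6.2), $\pi T=qI+O(\varepsilon)$, where the constant depends only on $\bar L$ and the weights. So $\pi T$ is invertible if $\varepsilon$ is small, and $L=T\bar L+\mathbb Ze_1$ is a lattice.

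For $u\in\mathcal K\cap K_U$, (6.2) and (6.3) give $Tu\in\mathbb QU+\mathbb Qe_1$. Hence $L\cap U$ contains $\bar m$ vectors with independent projections. If $\bar m=m-1$, it also contains a nonzero multiple of $e_1$. In both cases it spans $\mathbb RU$. ∎

## 7. Proof of Theorem 2

The sets $A_R=\operatorname{supp}\mu\cap\{|x|\le R\}$ form a large family, for which $\{0\}$ is tight. Starting from $\{0\}$, we build a tree of tight subgroups one node at a time, refining the family when needed. A node $U\neq\mathbb R^d$ receives children in one of two ways.

**(A)** If $U$ is not silent, its child is the group $U+\mathbb Zv$ from Lemma 6.1. This group has the same identity component as $U$.

**(B)** If $U$ is silent, then $\hat f$ vanishes on some $\mathcal O(U,M_U,S_U)$. A condition $\xi\cdot v\notin\mathbb Z$ with $v\notin\mathbb RU$ removes a nowhere dense subset of each component of $U^\perp$. By continuity of $\hat f$, we may therefore assume $S_U\subset\mathbb RU$. The children of $U$ are the groups $U[v]$ with $v\in S_U$. They are tight because they contain $U$ and lie in $\mathbb RU$. There is at least one child, since $\hat f(0)\ne0$.

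Heights increase, so the tree is finite and every branch ends at $\mathbb R^d$. Along one branch, the vectors used in steps of type (A) form a basis $e_1,\dots,e_d$. Each corresponding group $C_j$ contains a node with the same span, so it is tight.

Apply Proposition 6.2 to the nodes together with the $C_j$. We obtain a lattice $L$ such that $U^0+(L\cap U)$ has finite index in $U$ for every node $U$. Replacing $L$ by $\frac1nL$ for a suitable $n$, we may assume that
$$U\subset U^0+L\ \text{ for all nodes},\qquad \tfrac1{M_U}U\subset U^0+L\ \text{ for nodes of type (B)}.\tag{7.1}$$

Let $\xi\in L^\perp\setminus\{0\}$, and choose a highest node $U$ with $\xi\in U^\perp$. Then $U\ne\mathbb R^d$, and $\xi$ takes integer values on $U^0+L$.

If $U$ had type (A), then by (7.1) $\xi$ would also take integer values on its child. This contradicts the choice of $U$, so $U$ has type (B). By (7.1), $\xi\in(\frac1{M_U}U)^\perp$. By the choice of $U$, $\xi\cdot v\notin\mathbb Z$ for every $v\in S_U$. Hence $\xi\in\mathcal O(U,M_U,S_U)$, and $\hat f(\xi)=0$.

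Thus every nonconstant Fourier coefficient of the $L$-periodic function $\sum_{\lambda\in L}1_\Omega(x-\lambda)$ vanishes. The function is constant almost everywhere, so $\Omega$ multi-tiles with $L$. ∎

## References

[Bh] S. Bhattacharya, Periodicity and decidability of tilings of $\mathbb Z^2$, *Amer. J. Math.* 142 (2020).

[Bo] M. Balko, J. Grebík et al., Bolzano: case studies in LLM-assisted mathematical research, arXiv:2604.16989.

[DGGM1] J. de Dios Pont, J. Grebík, R. Greenfeld, J. Madrid, Periodicity and decidability of translational tilings by rational polygonal sets (2024).

[DGGM2] J. de Dios Pont, J. Grebík, R. Greenfeld, J. Madrid, Translational tilings by axis-parallel polygonal sets, arXiv:2610.15785.

[ESS] J.-H. Evertse, H. P. Schlickewei, W. M. Schmidt, Linear equations in variables which lie in a multiplicative group, *Ann. of Math.* 155 (2002).

[FK] H. Furstenberg, Y. Katznelson, An ergodic Szemerédi theorem for commuting transformations, *J. Analyse Math.* 34 (1978).

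[GKRS] N. Gravin, M. N. Kolountzakis, S. Robins, D. Shiryaev, Structure results for multiple tilings in 3D, *Discrete Comput. Geom.* 50 (2013).

[GL] S. Grepstad, N. Lev, Multi-tiling and Riesz bases, *Adv. Math.* 252 (2014).

[GRS] N. Gravin, S. Robins, D. Shiryaev, Translational tilings by a polytope, with multiplicity, *Combinatorica* 32 (2012).

[GT] R. Greenfeld, T. Tao, A counterexample to the periodic tiling conjecture, *Ann. of Math.* 200 (2024).

[Ke] R. Kenyon, Rigidity of planar tilings, *Invent. Math.* 107 (1992).

[Ko1] M. N. Kolountzakis, On the structure of multiple translational tilings by polygonal regions, *Discrete Comput. Geom.* 23 (2000).

[Ko2] M. N. Kolountzakis, Multiple lattice tiles and Riesz bases of exponentials, *Proc. Amer. Math. Soc.* 143 (2015).

[KS] J. Kari, M. Szabados, An algebraic geometric approach to Nivat's conjecture, arXiv:1605.05929.

[Liu] B. Liu, Periodic structure of translational multi-tilings in the plane, arXiv:1809.03440.

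[Lü] W. Lück, Approximating $L^2$-invariants by their finite-dimensional analogues, *Geom. Funct. Anal.* 4 (1994).

[LW] J. C. Lagarias, Y. Wang, Tiling the line with translates of one tile, *Invent. Math.* 124 (1996).

[Mc] P. McMullen, Convex bodies which tile space by translation, *Mathematika* 27 (1980).

[OA] OpenAI, A translational tile with no fully periodic tiling in dimension three, preprint (2026), github.com/openai/math.

[Or] I. Oren, Admissible functions with multiple discontinuities, *Israel J. Math.* 42 (1982).

[Ve] B. A. Venkov, On a class of Euclidean polytopes, *Vestnik Leningrad Univ.* 9 (1954).

[Ya] Q. Yang, On multiple translative tiling in the plane, arXiv:1809.04272.

[YZ] Q. Yang, C. Zong, Multiple translative tilings in Euclidean spaces, arXiv:1711.02514.

[Zh] T. Zhang, Both directions of Fuglede's conjecture fail in dimension two, arXiv:2607.15632.
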